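\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem*{mthm}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\saw}[1]{\langle #1\rangle}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}

\title{All dispersing Fermi--Ulam models are ergodic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We give a short proof that every dispersing Fermi--Ulam model is
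  ergodic. De Simoi and Dolgopyat obtained this result from a Growth
  Lemma, under a complexity assumption at infinite energy. We need
  neither, and we do not construct invariant manifolds. An
  integration by parts shows that invariant sets have locally finite
  perimeter, and the direction of the singularity curves then forces
  the perimeter to vanish.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In a Fermi--Ulam model a particle bounces elastically between a wall
at rest and a wall that oscillates periodically. Between bounces its
velocity is constant. The walls do not recoil, so the system is
specified by their distance $\ell(t)>0$, a continuous function of
period~$1$.

Ulam~\cite{U} proposed the model as a test case for Fermi's
mechanism for the acceleration of cosmic rays~\cite{F}. The outcome
depends on the smoothness of $\ell$. If $\ell$ is smooth enough, KAM
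curves confine the energy~\cite{P,LL}. If the velocity of the wall
jumps, there may be unbounded orbits~\cite{Z}. For one jump per
period, De Simoi and Dolgopyat~\cite{DD12} showed that the dynamics at
large energies is asymptotic to a sawtooth map with parameter
\[
  \Delta=\ell(0)\,\bigl(\ell'(0^+)-\ell'(1^-)\bigr)\int_0^1\ell^{-2}\,dt,
\]
which is hyperbolic when $\Delta\notin[0,4]$. In~\cite{DD25} they
singled out a class of models that are hyperbolic at all energies.

\begin{mydef}
  A Fermi--Ulam model is \emph{dispersing} if the restriction of
  $\ell$ to $[0,1]$ is of class $C^3$ and satisfies $\ell''\ge\cK$ for
  some $\cK>0$.
\end{mydef}

A collision with the moving wall is described by its time $t$ modulo
$1$ and by the speed $w$ of the particle relative to the wall. The
\emph{collision map} $\cF$ sends each such collision to the next one.
It is defined almost everywhere on $(0,1)\times(0,\infty)$ and
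preserves the infinite measure $d\mu=w\,dt\,dw$. The model is
\emph{ergodic} if, for every measurable $\cF$-invariant set, either the
set or its complement is $\mu$-null.

\begin{mthm}
  Every dispersing Fermi--Ulam model is ergodic.
\end{mthm}

The main result of~\cite{DD25} is this statement for models that are
of class $C^5$ and \emph{regular at infinity}. The latter condition
bounds the number of itineraries that a point can have under the
limiting sawtooth map. It is verified in~\cite{DD25} when
$|\Delta|>1/2$ and for all but countably many other $\Delta$, and the
remaining case is left open there. For instance, Ulam's piecewise
quadratic wall
\[
  \ell(t)=1+a\,(t-1/2)^2,\qquad 0\le t\le1,
\]
was known to be ergodic for $a>0$ outside a countable subset of
$(0,1/4)$. By the Main Theorem there are no exceptions.

An orbit $(t_n,w_n)$ of $\cF$ is \emph{oscillatory} if
$\liminf w_n<\infty=\limsup w_n$. As in~\cite{DD25}, ergodicity has
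the following consequence.

\begin{cor}\label{c:osc}
  In every dispersing Fermi--Ulam model, $\mu$-almost all orbits are
  oscillatory.
\end{cor}

The usual route to ergodicity of a hyperbolic system with
singularities is the argument of Hopf~\cite{H}. One constructs stable
and unstable manifolds, proves that they are absolutely continuous,
and shows that enough of them are long. For finite measures the first
two steps are covered by~\cite{KS}, and the third is Sinai's
method~\cite{S,SC,LW}. Lenci~\cite{Le} carried out this program for
certain billiards with infinite measure. In~\cite{DD25} it is based on
a Growth Lemma (see~\cite{ChM}), which requires homogeneity strips, an
induced map with an adapted metric, and a detailed study of how
singularity curves meet. The assumption at infinity enters through
this last point.

We work instead with the indicator function $f$ of an invariant set.
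Let $X$ be a vector field spanning the stable direction. We show that
the distributional derivatives of $X$, and the divergence of $fX$, are
locally finite measures whose singular parts sit on the future
singularity curves. Together with the time-reversed statement, this
implies that the invariant set has finite perimeter. It also implies
that, wherever the boundary of the set is increasing, it lies on
future singularity curves. These curves are decreasing, so the
increasing part of the boundary has length zero. By time reversal so
does the decreasing part. All the dynamical estimates are integrals
with respect to area, and it is irrelevant how many singularity curves
meet at a point. To obtain these estimates we unfold the collisions,
which turns the motion during one period into an order-preserving
differential equation.

Several ingredients come from earlier work. The invariant cones and
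the treatment of Jacobi fields are standard for billiards, and were
adapted to this model in~\cite{DD25}. Summing the contraction rates
over neighborhoods of the singularities, and using the direction of
the singularity curves, are the two main ideas of Sinai's method as
presented by Liverani and Wojtkowski~\cite{LW}; versions of the first
for infinite measure are due to Lenci~\cite{Le}. The mollification in
Section~\ref{ss:perimeter} is the commutator estimate of DiPerna and
Lions~\cite{DL}. Bounded variation is a classical tool for piecewise
expanding maps (see~\cite{Li}). Weak derivatives of invariant functions
are also the basis of a recent preprint on triangular
billiards~\cite{OAI}, which builds on work of Forni and Moll in a
setting without hyperbolicity. Finally, recurrence was proved for $C^5$
walls in~\cite[Theorem~4]{DD12}. We include a short proof based on the
same principle, namely that the sawtooth map has no drift. Thus we rely
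only on the ergodic theorems of Birkhoff and Hopf and on textbook
facts about functions of bounded variation, recalled in
Section~\ref{s:invariant}.

The paper is organized as follows. Section~\ref{s:hyp} introduces the
period map and states a criterion for local ergodicity. Its hypotheses
are checked in Sections~\ref{s:sing} and~\ref{s:estimates}, and it is
proved in Section~\ref{s:invariant}. Section~\ref{s:large} deals with
recurrence. The Main Theorem is deduced in Section~\ref{s:erg}, and
Section~\ref{s:open} lists some questions.

\medskip
\noindent\textbf{Conventions on constants.} The letter $C$ and the
symbol $O(\cdot)$ refer to positive constants that vary from place to
place. They depend only on the system and, once a disc $U$ has been
fixed, on $U$. Integrals with no measure indicated are taken with
respect to area.

\section{Hyperbolicity}\label{s:hyp}

\subsection{Unfolding}\label{ss:unfold}
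Put $L=\ell(0)=\max\ell$ and $\Theta=\int_0^1\ell^{-2}dt$. Let a point
$q\in[-\ell(t),\ell(t)]$ move with constant velocity $v$ until it
reaches an endpoint $\eps\ell(t)$, $\eps=\pm1$, with relative speed
$w=\eps v-\ell'(t)>0$. We call this a \emph{collision of sign $\eps$},
and we let the point re-enter from the opposite endpoint:
\begin{equation}\label{e:rule}
  (q,v)\mapsto\bigl(q-2\eps\ell(t),\;v-2\eps\ell'(t)\bigr).
\end{equation}
At a \emph{tangency} ($w=0$) the point continues undisturbed; by
convexity it does not leave the interval there. The function $|q(t)|$
is then an orbit of the Fermi--Ulam model. Each orbit is obtained
twice, since the dynamics commutes with $(q,v)\mapsto(-q,-v)$.

Let $M=(-L,L)\times\bR$, and consider for $0\le t\le1$ the trajectory
with initial condition $x=(q_0,v_0)\in M$. The classical adiabatic
invariant
\[
  p=\ell v-\ell'q
\]
is unchanged by~\eqref{e:rule}, equals $\eps\ell w$ at a collision, and
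satisfies $\dot p=-\ell''q$ between collisions. Hence
\begin{equation}\label{e:p}
  p(t)=Lv_0+O(1),\qquad |v(t)|,\,w\le C(1+|v_0|).
\end{equation}
After a collision of sign $\eps$ the convex function $\ell+\eps q$
starts from $0$ with positive derivative, so it stays positive until
the next collision. Therefore \emph{all collisions in one period have
the same sign}. In particular the point travels at least $2\min\ell$
between two of them, and by~\eqref{e:p} they are finite in number.

Let $m(t)$ be the sum of the signs of the collisions in $(0,t)$, and set
\[
  Q=q+2m\ell,\qquad y=Q/\ell .
\]
By~\eqref{e:rule} the function $Q$ is $C^1$, and
\begin{equation}\label{e:unfold}
  \ddot Q=2m\,\ell'',\qquad |y-2m|\le1,\qquad \dot y=p/\ell^2 ,
\end{equation}
the first equation holding between collisions. For two trajectories,
$Q_2(t)>Q_1(t)$ implies $m_2(t)\ge m_1(t)$. This gives a comparison
principle:
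\begin{equation}\label{e:compare}
  Q_2-Q_1\text{ is convex on every interval where it is positive.}
\end{equation}

\subsection{The period map}
Let $S\subset M$ be the set of initial conditions whose trajectory has
a tangency in $(0,1)$ or satisfies $|q(1)|=L$. For $x\notin S$ let
$Tx=(q(1),v(1))\in M$. By the implicit function theorem $M\setminus S$
is open and $T$ is $C^2$ on it. We will see in Lemma~\ref{l:sing} that
$S$ has zero area. Let $J(q,v)=(q,-v)$. Then $JT^{-1}J$ is the period
map of the wall $\ell(1-t)$, which is again dispersing. So whatever we
prove for $T$ holds for $JT^{-1}J$ as well.

Denote by $t_1<t_2<\cdots$ the collision times of $x$, and by $\eps_i$
and $w_i$ the corresponding signs and relative speeds. Let $\partial$
be a directional derivative with respect to $x$. The \emph{Jacobi field}
$\zeta(t)=\partial q(t)$ is affine between collisions. We write
$\zeta_i=\zeta(t_i)$ and $\dot\zeta_i^\pm=\dot\zeta(t_i^\pm)$.
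Differentiating $q(t_i^-)=\eps_i\ell(t_i)$ and the definition of $w_i$
gives
\begin{equation}\label{e:dt}
  \partial t_i=-\eps_i\zeta_i/w_i,\qquad
  \partial w_i=\eps_i\dot\zeta_i^--\ell''(t_i)\,\partial t_i .
\end{equation}
The collision at $t_i$ adds
$-2\eps_i\bigl(\ell(t_i)+\ell'(t_i)(t-t_i)\bigr)$ to $q(t)$. The
variation of this term is $-2\eps_i\ell''(t_i)(t-t_i)\,\partial t_i$.
Hence $\zeta$ is continuous at $t_i$, and
\begin{equation}\label{e:jacobi}
  \dot\zeta_i^+=\dot\zeta_i^-+R_i\zeta_i,\qquad
  R_i=2\ell''(t_i)/w_i>0 .
\end{equation}
Thus $DT$ is a product of matrices
$\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$, whose
flight times $s$ add up to $1$, and matrices
$\left(\begin{smallmatrix}1&0\\R_i&1\end{smallmatrix}\right)$. It
follows that
\begin{equation}\label{e:DT}
  DT=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad
  ad-bc=1,\quad a,b,d\ge1,\quad c\ge0 .
\end{equation}

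\begin{lem}\label{l:period}
  There is $\lambda\in(1,2]$ with the following property. If
  $x\in M\setminus S$ has no collision in $(0,1)$, then $v(1)=v_0$.
  Otherwise $|v(1)-v_0|\le C$ and $c\ge\lambda-1$.
\end{lem}
\begin{proof}
  The statements about $v(1)$ follow from the definition and
  from~\eqref{e:p}. By~\eqref{e:p} and~\eqref{e:unfold} the number of
  collisions is $|m(1)|=\Theta L|v_0|/2+O(1)$. If it is not zero, it is
  therefore at least $(1+|v_0|)/C$. Each $R_i$ is at least
  $1/(C(1+|v_0|))$, and $c\ge\sum R_i$.
\end{proof}

By~\eqref{e:dt} the map $x\mapsto(t_i,w_i)$ takes area to
$w\,dt\,dw$. Running time backwards, we recover $x$ and $i$ from
$(t_i,w_i,\eps_i)$. Almost every triple $(t,w,\eps)$ occurs, because
trajectories that have a tangency or meet a wall at an integer time
form one-parameter families, whose collisions lie on countably many
$C^1$ curves. Consequently, for every measurable $g\ge0$,
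\begin{equation}\label{e:flux}
  \int_M\;\sum_{t_i<1}g(t_i,w_i)=2\int g\,d\mu .
\end{equation}

\subsection{Invariant cones}
The rest of this section uses only~\eqref{e:DT}. We phrase it so that
it also covers the sawtooth map of Section~\ref{s:large}.

\begin{mydef}
  Let $M\subset\bR^2$ be open and let $S,S'\subset M$ be relatively
  closed sets of zero area. A \emph{positive map}, with singularity set
  $S$, is a $C^2$ diffeomorphism $T:M\setminus S\to M\setminus S'$
  satisfying~\eqref{e:DT}. Its \emph{reverse} is the positive map
  $\bar T=JT^{-1}J$ of $JM$, with singularity set $JS'$.
\end{mydef}

Let $S_n=\bigcup_{0\le k<n}T^{-k}S$ be the set where $T^n$ is not
defined. It is relatively closed and has zero area. Put
$S_\infty=\bigcup_nS_n$. Outside $S_n$ we write
\[
  DT^n=\begin{pmatrix}a_n&b_n\\c_n&d_n\end{pmatrix},\qquad
  B_n=\frac{c_n}{d_n},\qquad X_n=(1,-B_n).
\]
Thus $B_0=0$, and $X_n$ spans the direction that $DT^n$ makes
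horizontal. Contraction is measured by
\[
  \theta_0=1,\qquad \theta_n=\frac1{b_n}+\frac1{d_n}\quad(n\ge1).
\]

\begin{lem}\label{l:cones}
  Let $x\notin S_n$ be a point with $a_1/b_1\le\Lambda$, and let
  $0\le k\le n$. Then $B_k\le B_n\le\Lambda$, and
  \begin{equation}\label{e:cones}
    |DT^kX_n|\le C\theta_k,\qquad (B_n-B_k)\,\|DT^k\|\le C\theta_k,
  \end{equation}
  where $C$ depends only on $\Lambda$.
\end{lem}
\begin{proof}
  Let $k\ge1$. The rows of $DT^n$ are nonnegative combinations of the
  rows of $DT^k$, and these are nonnegative combinations of the rows of
  $DT$. Hence
  \[
    B_k\le B_n\le\frac{a_k}{b_k}=B_k+\frac1{b_kd_k},\qquad
    \frac{a_k}{b_k}\le\frac{a_1}{b_1}\le\Lambda .
  \]
  So the components $a_k-b_kB_n$ and $c_k-d_kB_n$ of $DT^kX_n$ lie in
  $[0,1/d_k]$ and $[-1/b_k,0]$ respectively. Moreover
  $\|DT^k\|\le(1+\Lambda)(b_k+d_k)$. This proves~\eqref{e:cones} for
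  $k\ge1$, and the case $k=0$ follows from $0\le B_n\le\Lambda$.
\end{proof}

In particular the limits $B=\lim B_n$ and $X=(1,-B)$ exist outside
$S_\infty$. The vector $X$ spans the stable direction.

\subsection{A criterion for local ergodicity}
A subset of $\bR^2$ is \emph{decreasing} if the slopes of all its
chords lie in a compact subinterval of $(-\infty,0)$. Recall that $T$ is
\emph{conservative} if there is no set $W$ of positive area whose
iterates $T^kW$ are pairwise disjoint.

\begin{mydef}
  An open disc $U$ with closure in $M$ is \emph{good} for the positive
  map $T$ if, for some $\Lambda\ge1$:
  \begin{enumerate}
  \item[(G1)] $a_1/b_1\le\Lambda$ and $B\ge1/\Lambda$ almost everywhere
    in $U$;
  \item[(G2)] $\sum_{k\ge0}\theta_k$ is integrable on $U$;
  \item[(G3)] $\sum_{k\ge0}\int_U\theta_k\,
    \one\{\dist(T^kx,S)<\delta\}\le\Lambda\delta$ for all
    $\delta\in(0,1)$;
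  \item[(G4)] $\sup_n|\nabla B_n|$ is integrable on $U$.
  \end{enumerate}
\end{mydef}

Here $\nabla B_n$ is the ordinary gradient on $U\setminus S_n$.
Condition (G3) plays the role of the tail bound in Sinai's method, and
(G4) replaces absolute continuity.

\begin{thm}[Local ergodicity]\label{t:local}
  Let $T$ be a conservative positive map. Assume that the singularity
  sets of $T$ and $\bar T$ are countable unions of decreasing sets. If
  $U$ is good for $T$ and $JU$ is good for $\bar T$, then the indicator
  function of any measurable $T$-invariant set is almost everywhere
  constant in $U$.
\end{thm}

The proof is given in Section~\ref{s:invariant}. In the next two
sections $T$ is the period map.

\section{Singularities}\label{s:sing}

The comparison principle yields all that we need to know about $S$.

\begin{lem}\label{l:sing}
  The set $S$ is a countable union of decreasing sets. Moreover, for
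  each $\alpha>0$ there is $C_\alpha$ such that
  \begin{equation}\label{e:nbhd}
    \int_M e^{-\alpha|v|}\,\one\{\dist(x,S)<\delta\}\le C_\alpha\delta,
    \qquad 0<\delta<1 .
  \end{equation}
\end{lem}
\begin{proof}
  For integers $j\ge0$ let
  \[
    \Gamma_j=\bigl\{x\in M:\ \max_{0\le t\le1}y(t)=2j+1\bigr\}.
  \]
  We claim that $S$ is covered by the sets $\Gamma_j$ and $-\Gamma_j$.
  Let $x\in S$. Replacing $x$ by $-x$ if necessary, we have
  $q(t_*)=\ell(t_*)$, where $t_*$ is a time of tangency or $t_*=1$. By
  the convexity argument of Section~\ref{ss:unfold}, collisions before
  $t_*$ have sign $+1$ and collisions after $t_*$ have sign $-1$. So
  $m(t)\le m(t_*)=:j$ for all $t$, with $j\ge0$, and
  $\max y=y(t_*)=2j+1$.

  Next we locate $\Gamma_j$, using~\eqref{e:p} and~\eqref{e:unfold}. If
  $v_0$ is below a suitable negative constant, then $y$ decreases and
  $\max y<1$. Otherwise $\max y=\Theta Lv_0+O(1)$. Hence
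  \begin{equation}\label{e:window}
    \Gamma_j\subset\{|v-2j/(\Theta L)|\le C\}.
  \end{equation}

  Now let $x_1\ne x_2$ belong to $\Gamma_j$, and write
  $x_2-x_1=(\delta q,\delta v)$. Let $\tau\in[0,1)$ be such that neither
  trajectory touches a wall during $[0,\tau]$. On that interval
  $Q_2-Q_1$ equals the affine function $\delta q+t\,\delta v$. Suppose
  that this affine function is positive on $[\tau,1]$.
  By~\eqref{e:compare},
  \[
    Q_2(t)-Q_1(t)\ge\delta q+t\,\delta v>0\qquad(\tau\le t\le1).
  \]
  Both $y_1$ and $y_2$ attain their maxima in $[\tau,1]$, so
  $\max y_2>\max y_1$, a contradiction. Exchanging $x_1$ and $x_2$, we
  see that the affine function cannot be negative on $[\tau,1]$ either.
  Therefore
  \begin{equation}\label{e:chord}
    \delta q=-t\,\delta v\quad\text{for some }t\in[\tau,1].
  \end{equation}

  On a compact subset of $M$ one value $\tau>0$ works for all points,
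  and then~\eqref{e:chord} says that the chords of $\Gamma_j$ have
  slopes in $[-1/\tau,-1]$. This proves the first assertion. Taking
  $\tau=0$ we get $|\delta q|\le|\delta v|$ for all chords of
  $\Gamma_j$. By~\eqref{e:window}, $\Gamma_j$ is then covered by
  $C/\delta$ discs of radius $2\delta$. So its $\delta$-neighborhood has
  area at most $C\delta$, uniformly in $j$. Summing over $j$ with the
  help of~\eqref{e:window} gives~\eqref{e:nbhd}.
\end{proof}

\section{Expansion and distortion estimates}\label{s:estimates}

A particle at rest with $|q|\le\min\ell$ never collides. We remove
these points and set
\[
  M^*=M\setminus\{(q,0):|q|\le\min\ell\}.
\]
This open set has full area, and it is connected because $\min\ell<L$.

\begin{prp}\label{p:good}
  Every disc $U$ with closure in $M^*$ is good for $T$.
\end{prp}

We fix such a disc for the rest of the section. Each point $(q,v)$ of
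its closure satisfies $|q|<L$ and $|q+tv|>\ell(t)$ for some $t>0$. By
compactness there are $\tau\in(0,1)$ and an integer $n_0$ such that the
first collision of every $x\in U\setminus S_\infty$ satisfies
\begin{equation}\label{e:first}
  \tau<t_1<n_0,\qquad R_1\ge1/C .
\end{equation}

\subsection{Bounds for slopes}
On $U\setminus S$ the matrix $DT$ is the product of a nonnegative matrix
and $\left(\begin{smallmatrix}1&\tau\\0&1\end{smallmatrix}\right)$, the
latter acting first. Hence $a_1/b_1\le1/\tau$, and Lemma~\ref{l:cones}
applies on $U$.

Let $x\in U\setminus S_n$ have $N$ collisions in $(0,n)$, and let $\xi$
be the Jacobi field with initial vector $X_n$. It satisfies
$\xi(n)=1/d_n>0$ and $\dot\xi(n)=0$. Solving~\eqref{e:jacobi} backwards,
we see that $\xi$ is positive, convex and nonincreasing on $[0,n]$. We
claim that, with $t_0=0$ and $s_0=1$,
\begin{equation}\label{e:min}
  B_n=\min_{s_1,\dots,s_N}\;\sum_{i=1}^N
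  \left[\frac{(s_i-s_{i-1})^2}{t_i-t_{i-1}}+R_is_i^2\right],
\end{equation}
and that the minimum is attained at $s_i=\xi_i$. Indeed, the equations
for the unique critical point of this positive definite quadratic
function are~\eqref{e:jacobi} together with $\dot\xi_N^+=0$. At that
point the $i$-th term is $\xi_i\dot\xi_i^+-\xi_{i-1}\dot\xi_{i-1}^+$,
so the sum equals $-\xi(0)\dot\xi(0)=B_n$.

Keeping only the first term of~\eqref{e:min} and using~\eqref{e:first},
we obtain
\[
  B\ge B_{n_0}\ge\frac1{t_1+1/R_1}\ge\frac1C .
\]
This proves (G1).

\subsection{Expansion estimate}
Expansion per period is not uniform, since a slow particle may wait a
long time between collisions. It is uniform if we count only the
periods that contain a collision, and reaching a large speed takes many
such periods. This compensates for the infinite area of $M$.

\begin{lem}\label{l:expansion}
  There is $\alpha>0$ such that, for every measurable $g\ge0$ on $M$,
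  \[
    \sum_{k\ge0}\int_U\theta_k\cdot g\circ T^k\le
    C\int_M g\,e^{-\alpha|v|}.
  \]
\end{lem}
\begin{proof}
  Since $T$ preserves area, it suffices to show that for almost every
  $z=(q,v)\in M$
  \begin{equation}\label{e:visits}
    \sum_{k\ge0:\;T^{-k}z\in U}\theta_k(T^{-k}z)\le Ce^{-\alpha|v|}.
  \end{equation}
  For each $k$ in this sum, let $N(k)$ be the number of periods between
  $T^{-k}z$ and $z$ that contain a collision.

  Along any orbit, \eqref{e:DT} gives $b_1,d_1\ge1$ and
  \[
    b_{j+1}\ge b_j+d_j,\qquad d_{j+1}\ge c\,b_j+d_j,
  \]
  where $c$ is evaluated at the $j$-th iterate. So $\min(b_j,d_j)$ never
  decreases, and by Lemma~\ref{l:period} it grows by a factor of at
  least $\lambda$ in each period with a collision. Thus
  $\theta_k(T^{-k}z)\le C\lambda^{-N(k)}$. The same lemma gives
  $|v|\le C(1+N(k))$. Finally, if $k<k'$ and $N(k)=N(k')$, then the
  point $T^{-k'}z\in U$ has no collision for a time $k'-k$, so
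  $k'-k<n_0$. Hence $N(k)$ takes each value at most $n_0$ times, and the
  sum in~\eqref{e:visits} is at most
  $Cn_0\sum_{N\ge|v|/C-1}\lambda^{-N}$.
\end{proof}

\subsection{Distortion estimate}
For $x\in M\setminus S$ let $H(x)=\sum_{t_i<1}1/w_i$.

\begin{lem}\label{l:distortion}
  On $U\setminus S_n$ we have
  $|\nabla B_n|\le C\sum_{k<n}\theta_k\cdot H\circ T^k$.
\end{lem}
\begin{proof}
  Let $\partial$ be $\partial_q$ or $\partial_v$, and let $\zeta$ be the
  corresponding Jacobi field. Then $\zeta\ge0$ and $\dot\zeta\ge0$.
  By~\eqref{e:dt} and~\eqref{e:jacobi} we have
  $|\partial t_i|=\zeta_i/w_i$ and $|\partial w_i|\le\dot\zeta_i^+$.
  Since $\ell'''/\ell''$ is bounded, it follows that
  \[
    |\partial R_i|\le CR_i(\zeta_i+\dot\zeta_i^+)/w_i .
  \]
  The number $N$ in~\eqref{e:min} is locally constant on
  $U\setminus S_n$. When we differentiate that formula, the variation
  of the minimizer does not contribute, so
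  \[
    \partial B_n=\sum_{i=1}^N\Bigl[\xi_i^2\,\partial R_i+
    \bigl((\dot\xi_i^+)^2-(\dot\xi_i^-)^2\bigr)\partial t_i\Bigr].
  \]
  Because $\dot\xi_i^-+R_i\xi_i=\dot\xi_i^+\le0$, both $R_i\xi_i$ and
  $|\dot\xi_i^+|$ are at most $|\dot\xi_i^-|$. Therefore
  \[
    |\partial B_n|\le C\sum_{i=1}^N\frac1{w_i}
    \Bigl[\xi_i|\dot\xi_i^-|\,(\zeta_i+\dot\zeta_i^+)
    +|\dot\xi_i^-|^2\zeta_i\Bigr].
  \]
  The Wronskian $\xi\dot\zeta-\dot\xi\zeta=\xi\dot\zeta+|\dot\xi|\zeta$
  does not depend on time, and its initial value is $B_n$ or $1$. So
  $\xi_i\dot\zeta_i^+\le C$ and $|\dot\xi_i^-|\zeta_i\le C$, whence
  \[
    |\partial B_n|\le C\sum_{i=1}^N\frac{\xi_i+|\dot\xi_i^-|}{w_i}.
  \]
  The function $\xi+|\dot\xi|$ is nonincreasing, and at time $k$ it is
  at most $C\theta_k$ by~\eqref{e:cones}. Grouping the collisions by
  periods completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:good}]
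  We have already checked (G1). Lemma~\ref{l:expansion} with $g=1$ gives
  (G2). With $g=\one\{\dist(\cdot,S)<\delta\}$ it gives (G3), thanks
  to~\eqref{e:nbhd}. By Lemma~\ref{l:distortion}, (G4) follows from the
  choice $g=H$ once we know that $He^{-\alpha|v|}$ is integrable on $M$.
  By~\eqref{e:p} we have $e^{-\alpha|v|}\le Ce^{-w_i/C}$ whenever
  $t_i<1$, so~\eqref{e:flux} yields
  \[
    \int_MHe^{-\alpha|v|}\le
    C\int_0^1\!\!\int_0^\infty\frac{e^{-w/C}}{w}\,w\,dw\,dt<\infty .
    \qedhere
  \]
\end{proof}

\section{Invariant sets}\label{s:invariant}

Here we prove Theorem~\ref{t:local}. Throughout, $T$ and $U$ are as in
that theorem, $A$ is a measurable invariant set, and $f=\one_A$.

\subsection{Classical results}
We write $\bD(x,r)$ for an open disc and $\cH^1$ for one-dimensional
Hausdorff measure. A function in $L^1(U)$ has \emph{bounded variation}
if its distributional gradient is a finite measure. We use the following
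facts.

\smallskip
\noindent\emph{Hopf's ratio ergodic theorem} \cite[\S2.2]{A}.
Let $h>0$ be integrable on $M$ and let $g$ be bounded and measurable.
Since $T$ is conservative, almost everywhere
\[
  h_n:=\sum_{k<n}h\circ T^k\to\infty,\qquad
  \frac1{h_n}\sum_{k<n}(gh)\circ T^k\to\bar g .
\]
Here $\bar g$ is the conditional expectation of $g$, for the finite
measure $h\,dx$, given the $\sigma$-algebra of invariant sets.

\smallskip
\noindent\emph{Poincar\'e's inequality} \cite[\S5.6]{EG}.
If $u$ has bounded variation in a disc $\bD$ of radius $r$, and $\beta$
is its mean, then $\int_\bD|u-\beta|\le Cr|Du|(\bD)$.

\smallskip
\noindent\emph{De Giorgi's theorem} \cite[\S5.7]{EG}.
If $\one_A$ has bounded variation in $U$, there are a Borel set
$\partial^*\!A\subset U$ with $\cH^1(\partial^*\!A)<\infty$ and a Borel
field $\bn$ of unit vectors on it, such that:
\begin{enumerate}
\item[(i)] $D\one_A=\bn\,\cH^1|_{\partial^*\!A}$;
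\item[(ii)] for $x\in\partial^*\!A$, the indicator function of $(A-x)/r$
  tends in $L^1_{\rm loc}$, as $r\to0$, to that of the half-plane
  $\{z:z\cdot\bn(x)>0\}$;
\item[(iii)] up to an $\cH^1$-null set, $\partial^*\!A$ is a countable
  union of sets $K_j$, each contained in a $C^1$ curve to which
  $\bn|_{K_j}$ is normal.
\end{enumerate}

\smallskip
\noindent\emph{The density theorem} \cite[Theorem~2.56]{AFP}.
Let $\nu$ be a finite Borel measure on $U$ and $E\subset U$ a Borel set
with $\nu(E)=0$. If $\limsup_{r\to0}\nu(\bD(x,r))/r$ is bounded below on
$E$ by a positive constant, then $\cH^1(E)=0$.

\subsection{Integration by parts}

\begin{prp}\label{p:parts}
  There is a finite measure $\nu$ on $U$, absolutely continuous on
  $U\setminus S_\infty$, such that for all $\phi\in C^1_c(U)$
  \begin{equation}\label{e:parts}
    \Bigl|\int B\,\nabla\phi\Bigr|\le\int|\phi|\,d\nu,\qquad
    \Bigl|\int f\,X\cdot\nabla\phi\Bigr|\le\int|\phi|\,d\nu .
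  \end{equation}
\end{prp}

\begin{proof}
  \emph{Step 1: the measure.} On $U$ consider the functions
  \[
    e_k=\delta^{-1}\theta_k\,\one\{\dist(T^kx,S)<\delta\},\qquad
    G=\sup_n|\nabla B_n| .
  \]
  By (G3) there is a sequence $\delta\to0$ along which, for every $k$,
  the measures $e_k\,dx$ converge to a measure $\sigma_k$ when tested
  against $C_c(U)$, and $\sum_k\sigma_k(U)\le\Lambda$. All limits in
  $\delta$ are taken along this sequence. On a compact subset of the
  open set $U\setminus S_{k+1}$, the function $e_k$ vanishes for small
  $\delta$. So $\sigma_k$ is concentrated on $S_{k+1}$. We will take
  \[
    \nu=G\,dx+C\sum_k\sigma_k
  \]
  with $C$ large. This measure is finite by (G4), and it is absolutely
  continuous outside $S_\infty$.

  \emph{Step 2: cutoffs.} Let $\psi:M\to[0,1]$ be a $(2/\delta)$-Lipschitz
  function that equals $0$ where $\dist(\cdot,S)\le\delta/2$ and $1$
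  where $\dist(\cdot,S)\ge\delta$. Define
  \[
    \chi_n=\prod_{k<n}\psi\circ T^k\ \text{ on }M\setminus S_n,\qquad
    \chi_n=0\ \text{ on }S_n .
  \]
  If $x\in S_n$, then $T^kx\in S$ for some $k<n$, and $T^k$ is continuous
  near $x$. So $\chi_n$ vanishes in a neighborhood of $S_n$, and it is
  locally Lipschitz on $M$. Also $1=\chi_0\ge\chi_1\ge\cdots\ge0$, and
  $\chi_n\to1$ outside $S_n$ as $\delta\to0$. By the chain rule
  and~\eqref{e:cones}, for $k<n$ we have almost everywhere in $U$
  \begin{equation}\label{e:cutoff}
    (B_n-B_k)\,|\nabla(\psi\circ T^k)|\le Ce_k,\qquad
    |X_n\cdot\nabla(\psi\circ T^k)|\le Ce_k .
  \end{equation}

  \emph{Step 3: the first inequality.} The function
  \[
    \tilde B=\sum_{k=0}^{n-1}\chi_{k+1}(B_{k+1}-B_k)
  \]
  is locally Lipschitz on $U$, and it tends to $B_n$ boundedly almost
  everywhere as $\delta\to0$. Summing by parts,
  \[
    \nabla\tilde B=\sum_{k=1}^{n-1}(\chi_k-\chi_{k+1})\nabla B_k
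    +\chi_n\nabla B_n+\sum_{k=0}^{n-1}(B_{k+1}-B_k)\nabla\chi_{k+1}.
  \]
  The coefficients of the $\nabla B_k$ are nonnegative and add up to at
  most $1$. Moreover $B_{k+1}\ge B_k$ and
  $|\nabla\chi_{k+1}|\le\sum_{j\le k}|\nabla(\psi\circ T^j)|$. Hence,
  by~\eqref{e:cutoff},
  \[
    |\nabla\tilde B|\le G+\sum_{j<n}(B_n-B_j)\,|\nabla(\psi\circ T^j)|
    \le G+C\sum_{j<n}e_j .
  \]
  Integrate $\tilde B\,\nabla\phi$ by parts, let $\delta\to0$, and then
  let $n\to\infty$. This gives the first inequality in~\eqref{e:parts}.

  \emph{Step 4: the second inequality.} Fix $h(x)=e^{-|x|^2}$ and
  $g\in C^1_c(M)$ with $0\le g\le1$. The ratio
  \[
    u_n=\frac1{h_n}\sum_{k<n}(gh)\circ T^k
  \]
  is $C^1$ outside $S_n$ and takes values in $[0,1]$. The gradients of
  $gh$ and $h$ are bounded, so~\eqref{e:cones} gives
  \[
    |X_n\cdot\nabla u_n|\le\frac{C_g}{h_n}\sum_{k\ge0}\theta_k
  \]
  almost everywhere in $U$, with $C_g$ independent of $n$. Now
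  $h_n\to\infty$, and $h_n\ge h\ge1/C$ on $U$. By (G2) and dominated
  convergence, $X_n\cdot\nabla u_n\to0$ in $L^1(U)$.

  The vector field $\chi_nu_nX_n$ is locally Lipschitz on $U$, and
  by~\eqref{e:cutoff}
  \begin{align*}
    |\dive(\chi_nu_nX_n)|
    &=|\chi_n\,X_n\cdot\nabla u_n-\chi_nu_n\,\partial_vB_n
      +u_n\,X_n\cdot\nabla\chi_n|\\
    &\le|X_n\cdot\nabla u_n|+G+C\sum_{k<n}e_k .
  \end{align*}
  Integrating by parts against $\phi$ and letting $\delta\to0$, we get
  \[
    \Bigl|\int u_n\,X_n\cdot\nabla\phi\Bigr|\le
    \int|\phi|\,|X_n\cdot\nabla u_n|+\int|\phi|\,d\nu .
  \]
  As $n\to\infty$, Hopf's theorem yields
  $|\int\bar g\,X\cdot\nabla\phi|\le\int|\phi|\,d\nu$, and this bound
  does not depend on $g$. Finally let $g\to f$ in $L^1(h\,dx)$. Since $A$
  is invariant, $\bar g\to f$ in $L^1(h\,dx)$, hence in $L^1(U)$. The
  second inequality in~\eqref{e:parts} follows.
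\end{proof}

\subsection{The perimeter of an invariant set}\label{ss:perimeter}
We first observe that $S_\infty$ is a countable union of decreasing
sets. Indeed, $DT^{-k}$ takes $(1,-s)$, with $s>0$, to a vector of the
form $(d_k+sb_k,\,-c_k-sa_k)$, whose slope is again negative. As
$T^{-k}$ is $C^1$ on its open domain, the part of a decreasing set in
that domain can be split into countably many small pieces with
decreasing images.

\begin{proof}[Proof of Theorem~\ref{t:local}]
  Let $\rho\ge0$ be a smooth radial function with integral $1$, compactly
  supported in the unit disc. Put $\rho_r(z)=r^{-2}\rho(z/r)$ and
  $f_r=f*\rho_r$. Suppose that $\bD=\bD(x,r)\subset U$, and let $\beta$
  be the mean of $B$ on $\bD$. Then $\beta\in[1/\Lambda,\Lambda]$, and
  \begin{align*}
    (\partial_q-\beta\partial_v)f_r(x)
    &=\int f(z)\,X(z)\cdot(\nabla\rho_r)(x-z)\,dz\\
    &\quad+\int f(z)\,(B(z)-\beta)\,(\partial_v\rho_r)(x-z)\,dz .
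  \end{align*}
  By the second inequality in~\eqref{e:parts}, the first integral is
  $O(r^{-2}\nu(\bD))$. The first inequality in~\eqref{e:parts} says that
  $|DB|\le\nu$, so by Poincar\'e's inequality the second integral obeys
  the same bound. Thus
  \begin{equation}\label{e:key}
    |(\partial_q-\beta\partial_v)f_r(x)|\le Cr^{-2}\nu(\bD(x,r)).
  \end{equation}
  Apply this to $\bar T$, $JU$ and $JA$, and reflect by $J$. We obtain a
  finite measure $\nu'$ on $U$ and numbers
  $\beta'=\beta'(x,r)\in[1/C,C]$ such that
  \[
    |(\partial_q+\beta'\partial_v)f_r(x)|\le Cr^{-2}\nu'(\bD(x,r)).
  \]
  Together the two estimates give
  $|\nabla f_r(x)|\le Cr^{-2}(\nu+\nu')(\bD(x,r))$. By Fubini's theorem
  the integral of the right hand side over all $x$ with
  $\bD(x,r)\subset U$ is bounded uniformly in $r$. Hence $f$ has bounded
  variation in $U$, and De Giorgi's theorem applies. Write
  $\bn=(\bn_1,\bn_2)$ and
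  \[
    E=\{x\in\partial^*\!A:\ \bn_1(x)\bn_2(x)\le0\}.
  \]
  We show that $\cH^1(E)=0$.

  Consider first $E\setminus S_\infty$. For $x\in E$, property (ii) gives
  \[
    r\nabla f_r(x)=\int f(x-rz)\nabla\rho(z)\,dz\to\rho_0\,\bn(x)
    \qquad(r\to0),
  \]
  where $\rho_0>0$ is the integral of $\rho$ over a line through the
  origin. On $E$ we have
  $|\bn_1-\beta\bn_2|=|\bn_1|+\beta|\bn_2|\ge1/\Lambda$. So~\eqref{e:key}
  implies
  \[
    \liminf_{r\to0}\nu(\bD(x,r))/r\ge1/C\qquad(x\in E).
  \]
  The set $E$ has finite length, hence zero area, and therefore
  $\nu(E\setminus S_\infty)=0$. By the density theorem,
  $\cH^1(E\setminus S_\infty)=0$.

  Next consider $E\cap S_\infty$. Let $\Gamma$ be a decreasing set and
  let $K_j$ be as in (iii). Suppose that a point of $E\cap K_j\cap\Gamma$
  is not isolated in this set. The tangent at that point to the curve
  containing $K_j$ is then a limit of chords of $\Gamma$, so its slope is
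  finite and negative. This means $\bn_1\bn_2>0$, contrary to the
  definition of $E$. So $E\cap K_j\cap\Gamma$ consists of isolated points
  and is countable. It follows that $\cH^1(E\cap S_\infty)=0$.

  The same argument for $\bar T$ shows that the part of $\partial^*\!A$
  where $\bn_1\bn_2\ge0$ is $\cH^1$-null as well. By (i), $Df=0$ in $U$,
  and so $f$ is almost everywhere constant there.
\end{proof}

\section{Dynamics for large energies}\label{s:large}

We return to the period map $T$ and verify the one remaining hypothesis
of Theorem~\ref{t:local}.

\begin{prp}\label{p:recurrence}
  The period map is conservative.
\end{prp}

\subsection{The sawtooth map}
In this section we use on $M$ the linear coordinates
\[
  y=q/L\in(-1,1),\qquad P=\Theta\,(Lv-\ell'(0^+)q),
\]
and we measure area by $dy\,dP$. In the notation of
Section~\ref{ss:unfold} these are $y(0)$ and $\Theta p(0)$. Let
$\saw{s}\in(-1,1]$ be the representative of $s$ modulo $2$, and put
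$\gamma=-\Delta=\Theta L(\ell'(1^-)-\ell'(0^+))>0$. The next lemma is the
leading term of the normal form of~\cite{DD12}.

\begin{lem}\label{l:normal}
  If $T(y,P)=(y_1,P_1)$ and $|P|$ is large, then
  \[
    y_1=\saw{y+P+O(|P|^{-1})},\qquad P_1=P+\gamma y_1+O(|P|^{-1}).
  \]
\end{lem}
\begin{proof}
  Away from the walls $q=\ell\saw{y}$. So $\dot p=-\ell''q$
  and~\eqref{e:unfold} give
  \[
    \frac{d}{dt}\,p^2=-\ell^3\ell''\,\frac{d}{dt}\saw{y(t)}^2 .
  \]
  The function $\saw{\cdot}^2$ is bounded and Lipschitz, and
  $\ell^3\ell''$ is $C^1$ on $[0,1]$. An integration by parts gives
  $p(t)^2=p(0)^2+O(1)$. With~\eqref{e:p}, this implies
  $p(t)=p(0)+O(|P|^{-1})$. Integrating $\dot y=p/\ell^2$ we obtain the
  formula for $y_1$. The formula for $P_1$ follows because at $t=1$ the
  quantity $p$ jumps by $(\ell'(1^-)-\ell'(0^+))Ly_1$.
\end{proof}

Dropping the errors, we arrive at the map
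\[
  \hat F(y,P)=\bigl(\saw{y+P},\;P+\gamma\saw{y+P}\bigr),
\]
which commutes with translation of $P$ by $2$. Reducing $P$ modulo $2$
gives the \emph{sawtooth map} $F$ of the square $(-1,1)^2$. Its
ergodicity is classical~\cite{V,Ch}, and it is also a simple instance of
Theorem~\ref{t:local}.

\begin{lem}\label{l:sawtooth}
  The map $F$ is ergodic.
\end{lem}
\begin{proof}
  $F$ is a positive map with constant derivative
  $\left(\begin{smallmatrix}1&1\\\gamma&1+\gamma\end{smallmatrix}\right)$,
  and it is conservative because the square has finite area. Its
  singularity set consists of finitely many segments of slopes $-1$ and
  $-\gamma/(1+\gamma)$. That of its reverse consists of finitely many
  segments of slopes $-\gamma$ and $-(1+\gamma)$. For both maps $B_n$ and
  $\theta_n$ do not depend on the point, $B\ge B_1>0$, and $\theta_n$
  decays geometrically. So every disc with closure in the square is good,
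  and Theorem~\ref{t:local} applies. The square is connected, which
  finishes the proof.
\end{proof}

\subsection{Recurrence}
A wandering set would carry a fixed amount of area across every high
energy level in each period. We show that the sawtooth map cannot
sustain such a flux.

\begin{proof}[Proof of Proposition~\ref{p:recurrence}]
  Suppose that $W$ is a bounded set of positive area with pairwise
  disjoint iterates. Let $P_k$ be the second coordinate of $T^kx$, and
  set
  \[
    Z_n=\max_{0\le k\le n}|P_k-P_0| .
  \]
  By Lemma~\ref{l:period}, $Z_n\le Cn$. Define $\hat Z_n$ in the same way
  for $\hat F$.

  Take an integer $N$ so large that $K=\{|P|\le2N\}$ contains $W$. Since
  \[
    \sum_{k\ge0}\Leb(W\cap T^{-k}K)=\sum_{k\ge0}\Leb(T^kW\cap K)
    \le\Leb K<\infty,
  \]
  almost every point of $W$ makes a last visit to $K$. Let $E$ be the set
  of points of $K$ that never return to $K$. The map sending a point of
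  $W$ to its last visit is injective and preserves area, so
  $\Leb E\ge\Leb W$.

  The sets $T^{-j}E$, $0\le j<n$, are pairwise disjoint. On $T^{-j}E$ we
  have $|P_j|\le2N<|P_n|$, and hence $\bigl||P_0|-2N\bigr|\le Z_n$. Using
  the symmetry $x\mapsto-x$, we conclude that
  \[
    n\Leb W\le2\Leb\{(y,P):\ |P|\le Z_n(y,P+2N)\}.
  \]
  Keep $n$ fixed and let $N\to\infty$. The sets on the right stay in
  $\{|P|\le Cn\}$. The $\hat F$-orbit of almost every $(y,P)$ avoids the
  discontinuities of $\hat F$, so Lemma~\ref{l:normal} shows that
  $Z_n(y,P+2N)\to\hat Z_n(y,P)$ almost everywhere. By Fatou's lemma,
  \[
    n\Leb W\le2\Leb\{|P|\le\hat Z_n\}\le2\int_{(-1,1)^2}(\hat Z_n+1).
  \]
  The last step uses that $\hat Z_n$ is $2$-periodic in $P$, and that
  $[-Z,Z]$ contains at most $Z+1$ points of any coset of $2\mathbb{Z}$.

  Under $\hat F$ we have $P_k-P_0=\gamma(y_1+\dots+y_k)$, where $y_j$ is
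  the first coordinate of the $j$-th iterate under $F$. The function $y$
  has mean zero on the square. By Lemma~\ref{l:sawtooth} and Birkhoff's
  theorem, $\hat Z_n/n\to0$ almost everywhere, and
  $\hat Z_n/n\le\gamma$. Dividing the previous inequality by $n$ and
  letting $n\to\infty$ gives $\Leb W=0$, a contradiction.
\end{proof}

\section{Ergodicity}\label{s:erg}

\begin{proof}[Proof of the Main Theorem]
  The period map $T$ is a positive map, and it is conservative by
  Proposition~\ref{p:recurrence}. Lemma~\ref{l:sing} and
  Proposition~\ref{p:good} apply to the walls $\ell(t)$ and $\ell(1-t)$,
  that is, to $T$ and to $\bar T$. Since $JM^*=M^*$,
  Theorem~\ref{t:local} shows that the indicator function of a
  $T$-invariant set is almost everywhere constant on each disc with
  closure in $M^*$. As $M^*$ is connected and has full area, $T$ is
  ergodic.

  Let $A_0$ be an $\cF$-invariant set of collisions. The forward orbit of
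  almost every $x\in M$ avoids $S$ and $\{v=0\}$, so it has infinitely
  many collisions. By~\eqref{e:flux} these avoid any given $\mu$-null
  set for almost every $x$. Hence, for almost every $x$, either all of
  them lie in $A_0$ or none does. The set of $x$ of the first kind is
  $T$-invariant modulo null sets, so either it or its complement has zero
  area. Applying~\eqref{e:flux} to the indicator function of $A_0$, or of
  its complement, we find that one of these two sets is $\mu$-null.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:osc}]
  Since $T$ is conservative and ergodic, almost every orbit visits any
  given set of positive area infinitely often. By~\eqref{e:flux}, the
  points having a collision with $w<1$ in the first period form such a
  set. So do those having a collision with $w>j$, for each integer $j$.
  Hence almost every $x\in M$ has an oscillatory orbit, and
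  by~\eqref{e:flux} so does $\mu$-almost every collision.
\end{proof}

\section{Open problems}\label{s:open}

(I) Our argument is qualitative. The Growth Lemma of~\cite{DD25} gives
quantitative information on individual unstable curves, which is the
usual starting point for limit theorems. We do not recover it, and we do
not know whether it holds without regularity at infinity.

(II) It is asked in~\cite{DD25} what happens when $\ell$ has several
corners per period. The comparison principle holds on each smooth arc.
At large energies, however, one obtains a composition of sawtooth maps
whose periods in $P$ need not be commensurable, so the proof of
recurrence would have to change.

(III) Theorem~\ref{t:local} relies on the cones being complementary
quadrants of the plane. It would be interesting to know whether invariant
sets can be shown to have finite perimeter for hyperbolic systems with
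more degrees of freedom.

\end{document}
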